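\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\newtheorem{ques}[prop]{Question}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dil}{dil}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\hg}{\hat g}
\newcommand{\N}{\nabla}
\newcommand{\del}{\partial}

\begin{document}

\title[Poincar\'e-Einstein fillings under $C^0$ deformations]{Existence and uniqueness of Poincar\'e-Einstein fillings under $C^0$ deformations of the conformal infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an a priori estimate for Poincar\'e-Einstein metrics near infinity which depends only on the oscillation of the conformal structure of the boundary, and on none of its derivatives. It follows that every conformal class on $S^3$ which is $C^0$-close to a given class of positive Yamabe constant bounds a Poincar\'e-Einstein metric on the ball. For every $n\geq 3$, each conformal class on $S^n$ which is $C^0$-close to the round class has exactly one filling, of any topology. The Witten-Yau connectedness theorem and the Li-Qing-Shi volume inequality are also stable in $C^0$. The Yamabe constant is unbounded below on all of these neighborhoods.
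\end{abstract}

\maketitle

\section{Introduction}

Let $\bar X^{n+1}$, $n\geq 3$, be a compact connected manifold with boundary, and let $X$ be its interior. A metric $g$ on $X$ is \emph{Poincar\'e-Einstein} if $\Ric=-ng$ and, for a defining function $\rho$, the metric $\rho^2g$ extends to a $C^2$ metric on $\bar X$ which induces a smooth conformal class on $\del X$. We call $(X,g)$ a \emph{filling} of this class. Two fillings are identified if an isometry between them extends continuously to the identity of the boundary.

\begin{ques}\label{mainq}
Which conformal classes have a filling, and when is it unique?
\end{ques}

If the Einstein equation is replaced by one scalar equation for the Ricci tensor, no condition on the class is needed. Gursky, Streets and Warren \cite{GSW} solve the $\sigma_k$-Ricci equation for a complete metric in any conformal class on $\bar X$, and describe Poincar\'e-Einstein metrics as the common solutions of these equations.

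For the Einstein equation itself, Graham and Lee \cite{GL} fill the classes which are close to the round sphere in a H\"older norm controlling at least two derivatives; see \cite{BL} for $C^{1,1}$ data. Uniqueness of the Graham-Lee metrics was proved in \cite{CGQ,CGJQ}. Gursky and Han \cite{GH} found classes on $S^7$ which cannot be filled on the ball. Very recently it was shown that every class on $S^3$ with positive Yamabe constant has a filling on $B^4$ \cite{Lor,MWYZ}, following a program of Anderson \cite{And08} and Chang-Ge \cite{CG}.

All of these results use the curvature of the boundary, either through a norm or through the Yamabe constant. A conformal structure, however, is an object of order zero, and its natural distance involves no derivatives.

\begin{defn}
The \emph{dilatation} between two conformal classes $c=[\hg]$ and $c'=[\hg']$ on a closed manifold is $\dil(c,c')=\max\log(\lambda_{\max}/\lambda_{\min})$, where $\lambda_{\max}$ and $\lambda_{\min}$ are the extreme eigenvalues of $\hg'$ relative to $\hg$.
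\end{defn}

Convergence in dilatation is $C^0$ convergence of suitable representatives. By Lohkamp's density theorem \cite{Loh}, every neighborhood in this topology contains metrics of arbitrarily negative Ricci curvature, so the Yamabe constant is unbounded below on it. Nevertheless, existence survives. All conformal classes in this paper are smooth.

\begin{thm}\label{existence}
Let $c_0$ be a conformal class on $S^3$ with positive Yamabe constant. There is $\delta>0$ such that every class $c$ with $\dil(c,c_0)<\delta$ has a filling on $B^4$.
\end{thm}

Near the round class we can answer both parts of Question \ref{mainq}, in every dimension.

\begin{thm}\label{unique}
For each $n\geq3$ there is $\delta_n>0$ with the following property. Let $c$ be a class on $S^n$ whose dilatation from the round class is less than $\delta_n$. Then there is exactly one Poincar\'e-Einstein manifold having $(S^n,c)$ as a boundary component. It has no other boundary component, it is diffeomorphic to $\R^{n+1}$, and it has negative sectional curvature.
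\end{thm}

Two basic facts restrict the fillings of a class with Yamabe constant $Y>0$. The boundary is connected \cite{WY}, and the volume of each ball is at least $(Y/Y(S^n))^{n/2}$ times its hyperbolic value \cite{LQS}. Both persist when the class is deformed in $C^0$. Write $V(R)$ for the volume of a ball of radius $R$ in $\HH^{n+1}$.

\begin{thm}\label{volume}
Let $(M^n,c_0)$ be closed and connected, with $Y(c_0)>0$, and let $R,\eta>0$. There is $\delta>0$ such that if a Poincar\'e-Einstein manifold $X$ has a boundary component $(M,c)$ with $\dil(c,c_0)<\delta$, then $\del X=M$ and
\[
\frac{\Vol B(p,R)}{V(R)}\geq\left(\frac{Y(c_0)}{Y(S^n)}\right)^{n/2}-\eta\qquad\text{for all }p\in X.
\]
\end{thm}

These theorems rest on a local and scale invariant estimate. It assumes nothing about the topology of $X$, its curvature, or the rest of its boundary.

\begin{thm}\label{collar}
There are positive constants $\epsilon,r,C$, depending only on $n$, with the following property. Let $(X,g)$ be Poincar\'e-Einstein. Suppose that on a coordinate ball $\{|y|<1\}\subset\del X$ the conformal class has a representative $\hg$ with $|\hg_{ij}-\delta_{ij}|\leq\epsilon$. Then the coordinates extend to coordinates $(z,y)$ on a half-ball $\{z\geq0,\ z^2+|y|^2<r^2\}\subset\bar X$, smooth for $z>0$, in which
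\[
g=z^{-2}\big(dz^2+\hg(0)+h\big),\qquad |h|+|z\del h|+|z^2\del^2h|\leq C\big(\osc\hg+z^{5/4}\big).
\]
\end{thm}

The main difficulty is that $\hg$ may oscillate at arbitrarily many scales, each of which produces a quadratic error. We choose coordinates in which a nonnegative quantity controlling the whole metric is subharmonic, so that these errors do not accumulate. A similar use of the maximum principle appears in Simon's work on Ricci flow from $C^0$ metrics \cite{Sim}. The size of the coordinate patch is then bounded below by a contradiction argument modeled on Anderson's estimate of the harmonic radius \cite{And90}. To identify the blow-up limit we use the volume comparison argument of Dutta-Javaheri \cite{DJ} and Li-Qing-Shi \cite{LQS}, as developed for flat boundaries in \cite{CG,Lor,MWYZ}. We do not settle Question \ref{mainq} for all classes on $S^3$, and our constants are not explicit.

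The paper is organized as follows. In section 2 we introduce the coordinates and derive their equations. In section 3 we construct the subharmonic function, and in section 4 we study limits of coordinate patches. Theorem \ref{collar} is proved in section 5, and the other three theorems in section 6. Section 7 contains brief remarks on large dilatation.

\section{Setup for Theorem \ref{collar}}

Let $B^+(a,r)=\{(z,y)\in\R\times\R^n: z>0,\ z^2+|y-a|^2<r^2\}$. Its \emph{base} is $\{0\}\times B(a,r)$. Put
\[
D_0=z\del_z,\qquad D_i=z\del_{y^i},\qquad |f|_m=\sum_{j\leq m}|D^jf|.
\]
Given a metric $g$ on a half-ball, set $\bar g=z^2g$ and write
\[
(\bar g^{ab})=I+u,\qquad u=\begin{pmatrix}-\phi&\beta^j\\ \beta^i&k^{ij}\end{pmatrix}.
\]
Thus $u=0$ is the hyperbolic metric. The metric is also hyperbolic when $\phi=\beta=0$ and $k$ is any constant matrix. We write $\Delta$ for the Laplacian of $g$. A small constant $\tau=\tau(n)$ will be fixed in this section and the next.

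\begin{defn}
Fix coordinates $y$ on an open subset of $\del X$, and a representative $\hg$ of the conformal class there. A \emph{harmonic chart} of radius $r$ at $a$ is a smooth embedding $F:B^+(a,r)\to X$, extending continuously to the base by the given coordinates, such that the pullback of $g$ satisfies
\begin{enumerate}
\item $\Delta\log z=-n$ and $\Delta y^i=0$;
\item $u$ extends continuously to the base, where $\phi=\beta=0$ and $I+k=\hg^{-1}$;
\item $|u|_2\leq\tau$.
\end{enumerate}
\end{defn}

The equation for $z$ is that of Fefferman and Graham \cite{FG}. The definition is invariant under dilations of $(z,y)$, if $\hg$ is rescaled so that its components are unchanged. A harmonic chart restricts to a harmonic chart on any smaller half-ball.

Put $E=|\phi|+|\beta|+|Du|$ and $E_2=E+|D^2u|$. Note that these quantities do not contain $k$ undifferentiated.

\begin{lemma}\label{equations}
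In a harmonic chart,
\begin{align}
\Delta k&=Q_1,\label{eqk}\\
\Delta\beta^i&=-(n-1)\beta^i-D_i\phi+Q_2,\label{eqb}\\
\Delta\phi&=2D_0\phi-2n\phi+Q_3,\label{eqp}\\
D_0\beta^i&=(n-1)\beta^i-\tfrac12D_i\phi+\ell(k)+Q_4,\label{odeb}\\
D_0\phi&=n\phi+\ell(k)+Q_5.\label{odep}
\end{align}
Here $\ell(k)$ denotes a linear combination of $Dk$ and $D^2k$ with constant coefficients. The $Q_j$ are smooth functions of $(u,Du,D^2u)$ with $|Q_j|\leq C|u|_2E_2$, and only $Q_5$ involves $D^2u$. Moreover $Q_1$ is a quadratic form in $(\beta,Du)$ whose coefficients are smooth in $u$.
\end{lemma}

\begin{proof}
In this proof gradients, Hessians and inner products refer to $\bar g$. We have $\Delta=z^2\bar\Delta-(n-1)z\N_{\N z}$, $|\N z|^2=1-\phi$ and $\langle\N z,\N y^i\rangle=\beta^i$. Condition (1) and the Einstein equation therefore read
\begin{equation}\label{gauge}
z\bar\Delta z=-n\phi,\qquad z\bar\Delta y^i=(n-1)\beta^i,\qquad z\,\overline{\Ric}=-(n-1)\N^2z.
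\end{equation}
Substituting these in the Bochner formula for pairs of coordinate functions gives
\begin{align*}
\Delta k^{ij}&=2z^2\langle\N^2y^i,\N^2y^j\rangle-2(n-1)\beta^i\beta^j,\\
\Delta\beta^i&=2z^2\langle\N^2z,\N^2y^i\rangle-z\langle\N y^i,\N\phi\rangle-(n-1)\beta^i+(2n-1)\phi\beta^i,\\
\Delta\phi&=-2z^2|\N^2z|^2+2z\langle\N z,\N\phi\rangle-2n\phi(1-\phi).
\end{align*}
Since $z\N^2z$ and $z\N^2y^i$ are linear in $Du$, this proves \eqref{eqk}--\eqref{eqp}.

Written out in coordinates, the first two equations of \eqref{gauge} become
\begin{align}
D_0\phi&=2n\phi+2D_i\beta^i-D_0\tr k+O(|u||Du|),\label{first}\\
D_0\beta^i&=(n-1)\beta^i-\tfrac12D_i\phi-D_jk^{ij}+\tfrac12D_i\tr k+O(|u||Du|).\label{second}
\end{align}
Equation \eqref{second} is \eqref{odeb}. Now let $\equiv$ denote equality modulo terms of the form $\ell(k)$ and $Q_5$. The trace of the third equation in \eqref{gauge} is $z^2\bar R=n(n-1)\phi$. The linear part of $\bar R$ is $\sum_a\del_a^2\tr u-\del_a\del_bu^{ab}$. Hence
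\[
n(n-1)\phi\equiv-D_iD_i\phi-2D_iD_0\beta^i\equiv-2(n-1)D_i\beta^i,
\]
where the last step applies $D_i$ to \eqref{second}. So $2D_i\beta^i\equiv-n\phi$, and \eqref{first} gives \eqref{odep}.
\end{proof}

Equations \eqref{eqk}--\eqref{eqp} form an elliptic system whose right side is $O(E)$. Let $u_0$ be a constant matrix with $\phi=\beta=0$. Interior estimates on hyperbolic balls of a fixed small radius show that
\begin{equation}\label{interior}
|u-u_0|_m(q)\leq C_m\sup_{\text{ball about }q}|u-u_0|.
\end{equation}
In particular $Du\to0$ at the base.

The next two lemmas hold for any metric on a half-ball with $|u|_1\leq\tau$, provided $\tau$ is small.

\begin{lemma}\label{barrier}
Let $\frac12\leq s\leq\frac52$. Then $\Delta z^s\leq-cz^s$. Suppose $f$ is continuous on the closure of $B^+(a,r)$, that $f\leq0$ on the base, and that $f\leq A$ and $\Delta f\geq-A(z/r)^s$ for some $A\geq0$. Then $f\leq CA(z/r)^s$ on $B^+(a,r/2)$.
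\end{lemma}

\begin{proof}
Let $\Delta_0$ be the hyperbolic Laplacian, so that $\Delta_0z^s=-s(n-s)z^s$. Let $\varrho$ be the hyperbolic distance to the bounding hemisphere, and put $H=(\cosh\varrho)^{-s}$. Then
\[
\Delta_0H=\big(s(s+1-n)\tanh^2\varrho-s\big)H\leq-cH.
\]
Since $|z^s|_2\leq Cz^s$ and $|H|_2\leq CH$, both functions remain strict supersolutions for $\Delta$. The maximum principle gives $f\leq AH+CA(z/r)^s$. Finally, $H\leq C(z/r)^s$ on $B^+(a,r/2)$.
\end{proof}

\begin{lemma}\label{geodesic}
Suppose a unit speed geodesic has $\dot z(0)\leq0$. Then, for as long as it stays in the half-ball, $z$ decreases, $z(t)\leq Cz(0)e^{-t/2}$, and its Euclidean length is at most $Cz(0)$.
\end{lemma}

\begin{proof}
Along the geodesic $w=-\log z$ satisfies $\ddot w=1-\dot w^2+O(\tau)$. So $\dot w$ stays nonnegative, and it exceeds $\frac12$ after a bounded time. The Euclidean speed is at most $2z$.
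\end{proof}

Next we show that an approximately harmonic chart can be corrected.

\begin{lemma}\label{correct}
There is $\eta_0=\eta_0(n)>0$ with the following property. Let $F:B^+(a,r)\to X$ be an embedding which extends to the base by the given coordinates and satisfies condition $(2)$. Suppose that
\[
|u|_4\leq\eta_0,\qquad |\Delta\log z+n|_3+|z^{-1}\Delta y|_3\leq\eta_0(z/r)^{1/2}.
\]
Then there is a harmonic chart of radius $r/2$ at $a$.
\end{lemma}

\begin{proof}
We may take $r=1$. Solve $\Delta f=-\Delta\log z-n$ and $\Delta Y=-\Delta y$ with zero boundary values on an exhaustion by smooth compact domains. By Lemma \ref{barrier}, $z^{1/2}$ and $z^{3/2}$ are barriers. In the limit we obtain solutions with $|f|\leq C\eta_0z^{1/2}$ and $|Y|\leq C\eta_0z^{3/2}$. By Schauder estimates the same bounds hold for $|f|_3$ and $|Y|_3$ on $B^+(a,\frac34)$.

For small $\eta_0$, the functions $(ze^f,y+Y)$ are therefore coordinates whose range contains $B^+(a,\frac12)$. They change $u$ by at most $C\eta_0z^{1/2}$ in the norm $|\cdot|_2$, so they define a harmonic chart.
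\end{proof}

By \cite{CDLS}, near its boundary a Poincar\'e-Einstein metric has the normal form
\begin{equation}\label{normal}
g=x^{-2}\big(dx^2+\hg-x^2P+O(x^{5/2})\big).
\end{equation}
Here $P$ is the Schouten tensor of $\hg$, and the error estimate holds with all $D$-derivatives. If $|\hg^{-1}-I|\leq\eta_0/2$, then Lemma \ref{correct} applies to these coordinates on a sufficiently small half-ball. So harmonic charts exist, but so far we have no lower bound for their radius.

\section{Construction of a subharmonic function}

\begin{lemma}\label{subharmonic}
There are constants $A_1,\dots,A_4\geq1$, depending only on $n$, such that the following holds if $\tau$ is small. In any harmonic chart, and for any constant matrix $k_0$ with $|k_0|\leq\tau$, the function
\[
\Phi=|Du|^2+A_1|\beta|^2+A_2\phi^2+A_3|Dk|^2+A_4|k-k_0|^2
\]
satisfies $\Delta\Phi\geq0$.
\end{lemma}

\begin{proof}
Put $K=|Dk|+|D^2k|$. In each displayed inequality below we omit an error $-C\tau E_2^2$ on the right.

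The commutator $[\Delta,D_a]$ is a combination of first and second $D$-derivatives with bounded coefficients. Differentiating \eqref{eqk}--\eqref{eqp} therefore gives
\begin{equation}\label{s1}
\Delta|Du|^2\geq|D^2u|^2-CE^2.
\end{equation}
By \eqref{eqb},
\[
\Delta|\beta|^2\geq2|D\beta|^2-2(n-1)|\beta|^2-C|\beta||D\phi|.
\]
By \eqref{odeb} we have $|D_0\beta|\geq(n-1)|\beta|-C(|D\phi|+K+\tau E_2)$. Since $n\geq3$ we have $(n-1)^2>n-1$, and it follows that
\begin{equation}\label{s2}
\Delta|\beta|^2\geq c\big(|D\beta|^2+|\beta|^2\big)-C\big(|D\phi|^2+K^2\big).
\end{equation}
By \eqref{eqp},
\[
\Delta\phi^2\geq2|D\phi|^2+4\phi(D_0\phi-n\phi).
\]
By \eqref{odep} we have $|D_0\phi-n\phi|\leq C(K+\tau E_2)$. Hence
\begin{equation}\label{s3}
\Delta\phi^2\geq c\big(|D\phi|^2+\phi^2\big)-CK^2.
\end{equation}
Finally, the right side of \eqref{eqk} is $O(E^2)$ and its derivative is $O(EE_2)$. So
\begin{align}
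\Delta|Dk|^2&\geq|D^2k|^2-C|Dk|^2,\label{s4}\\
\Delta|k-k_0|^2&\geq|Dk|^2.\label{s5}
\end{align}
The negative terms in each of \eqref{s1}--\eqref{s4} are controlled by positive terms in the later inequalities. Choosing $1\ll A_1\ll A_2\ll A_3\ll A_4$ and restoring the omitted errors, we find $\Delta\Phi\geq(c-C\tau)E_2^2$. Now choose $\tau$ small.
\end{proof}

\begin{prop}\label{estimate}
In a harmonic chart of radius $r$ at $a$ we have, on $B^+(a,r/4)$,
\begin{equation}\label{main}
|u-u(0,a)|_m\leq C_m\Big(\osc_{B(a,r)}\hg+(z/r)^{5/4}\Big).
\end{equation}
Consequently, on $B^+(a,r/100)$:
\begin{enumerate}
\item[(a)] if $\hg$ is Lipschitz, then $|u(z,y)-u(0,y)|+|Du|_m=O(z^{1/2})$;
\item[(b)] if $\hg_{ij}=\delta_{ij}$, then $|\beta|_m=O(z^{5/4})$ and $|k|_m+|\phi|_m=O(z^{5/2})$.
\end{enumerate}
The implied constants depend only on $n$, $m$, $r$ and the Lipschitz constant.
\end{prop}

\begin{proof}
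Take $k_0=k(0,a)$. Then $\Phi\leq C$ everywhere and $\Phi\leq C(\osc\hg)^2$ on the base. Apply Lemma \ref{barrier}, on a slightly smaller half-ball and with $s=\frac52$, to $\Phi-C(\osc\hg)^2$. This proves \eqref{main} for $m=0$, and \eqref{interior} gives the derivatives.

For (a), apply \eqref{main} on the half-ball of radius $\sqrt{rz}$ about $y$.

For (b), \eqref{main} gives $|u|_m=O(z^{5/4})$, so all the $Q_j$ are $O(z^{5/2})$. By \eqref{eqk} and Lemma \ref{barrier} we get $k=O(z^{5/2})$, and the same bound holds for its $D$-derivatives. Then \eqref{odep} reads $D_0(z^{-n}\phi)=O(z^{5/2-n})$. Integrating down from a fixed height gives $\phi=O(z^{5/2})$. The derivatives of $\phi$ are estimated from \eqref{eqp}.
\end{proof}

We also need to compare different charts. We say that a map $(z,y)\mapsto(z',y')$ is \emph{$O(z)$-close to} $(z,\psi(y))$ if for every $m$
\[
|\log(z'/z)|_m+\big|z^{-1}\big(y'-\psi(y)\big)\big|_m\leq C_mz.
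\]

\begin{lemma}\label{overlap}
Let $F$ and $F'$ be harmonic charts of radius one for the same representative $\hg$, with centers $a$ and $a'$. There is $\theta>0$ such that the following hold.
\begin{enumerate}
\item[(i)] Suppose the centers are the same point of $\del X$, and the boundary coordinates are related by $y'=\psi(y)$. Then $F(B^+(a,\theta))$ lies in the image of $F'$, and $F'^{-1}F$ is $O(z)$-close to $(z,\psi(y))$.
\item[(ii)] Let the centers be arbitrary. Suppose $F(z,y)=F'(z',y')$, where $(z,y)\in B^+(a,\theta)$ and $(z',y')\in B^+(a',\theta)$. Then some point of $\del X$ lies within $Cz$ of $y$ in the first coordinates and within $Cz'$ of $y'$ in the second.
\end{enumerate}
The constants depend only on $n$ and $\psi$.
\end{lemma}

\begin{proof}
(i) On the image of $F'$ let $\nu$ be the minimum of $\frac12$ and the Euclidean distance to $(0,a')$. Elsewhere set $\nu=\frac12$. By invariance of domain, $\nu$ is continuous on $\bar X$. Let $\mu(\rho)$ be the supremum of $\nu\circ F$ over $B^+(a,\rho)$. Then $\mu$ is continuous and $\mu(0^+)=0$.

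Suppose $\mu(\rho)<\frac12$. The half-ball $B^+(a,\rho)$ is a union of vertical semicircles centered at $(0,a)$. The map $F'^{-1}F$ sends each of them to a complete curve with hyperbolic geodesic curvature $O(\tau)$, whose endpoints are within $C\rho$ of $a'$. Such a curve stays a bounded distance from the hyperbolic geodesic with the same endpoints. Hence $\mu(\rho)\leq C\rho$. By continuity this bound holds for all $\rho$ below a fixed constant.

Apply this with nearby centers, and with the roles of the charts exchanged. On a fixed half-ball we obtain $C^{-1}z\leq z'\leq Cz$ and $|y'-\psi(y)|\leq Cz$. Since $\Delta(y'-\psi(y))=O(z^2)$, Lemma \ref{barrier} and Schauder estimates improve the second bound to $|y'-\psi(y)|_m=O(z^2)$. Computing $g^{-1}(dy',dy')$ in both charts and using condition (2), we see that $z'/z\to1$ at the base. The function $\log(z'/z)$ is harmonic, so it is also $O(z^2)$, with all its $D$-derivatives.

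(ii) At the common point choose a unit vector annihilated by $dz$ and $dz'$. By Lemma \ref{geodesic}, the geodesic in this direction stays in both charts and converges to a point with the required property.
\end{proof}

\section{Limits of collars}\label{limits}

In this section $(M,\hg)$ is either Euclidean space or a closed connected manifold with a smooth metric. Let $(X_j,g_j)$ be a sequence of Poincar\'e-Einstein manifolds. We assume that open sets exhausting $M$ are embedded in $\del X_j$, and that the conformal classes have representatives $\hg_j$ converging locally uniformly to $\hg$. We also assume that every point of $M$ is the center of harmonic charts $F_{j,a}$ in $X_j$, whose radius and boundary coordinates do not depend on $j$. When $M=\R^n$ we use the standard coordinates.

Choose base points $o_j$ with fixed coordinates in one of these charts, and cover $M$ by a locally finite family of charts. After passing to a subsequence, $(X_j,o_j)$ converges in the pointed Gromov-Hausdorff sense to a space $X_\infty$. By \eqref{interior} and Lemma \ref{overlap}, we may assume that the metrics in the charts and the transition maps converge smoothly on compact sets. The charts then converge to locally isometric open embeddings $F_a$ into $X_\infty$. By Lemma \ref{overlap}, their restrictions to small half-balls fit together to form an Einstein manifold $N\subset X_\infty$ with boundary at infinity $M$. Estimate \eqref{main} passes to the limit on every smaller half-ball. So the limit charts satisfy conditions (1)--(3) for $\hg$, and Proposition \ref{estimate} applies to them.

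We claim that near each point of $M$ the metric on $N$ can be written as
\begin{equation}\label{asymp}
z^2g=dz^2+\hg-z^2P+e,\qquad |e_{00}|_1+|e_{ij}|_1=O(z^{9/4}),\qquad |e_{0i}|_1=O(z^{5/4}).
\end{equation}
For $M=\R^n$ this is Proposition \ref{estimate}(b), and only this case is needed for Theorem \ref{collar}.

For closed $M$ we use the local regularity theorem of Biquard and Herzlich \cite{BH}. It applies to an Einstein metric on a half-ball with $z^2g=dz^2+\hg+O(z^\mu)$, where $\hg$ is smooth, $\mu>0$, and the estimate holds with $D$-derivatives. It states that the metric is polyhomogeneous after a change of coordinates asymptotic to the identity. By Proposition \ref{estimate}(a) this applies to $N$. Thus $N$ has the normal form \eqref{normal} with conformal infinity $[\hg]$, and in particular \eqref{asymp} holds.

The next proposition adapts the argument of \cite{LQS,MWYZ} to this setting. Put $s=\frac{n-2}2$ and $L=-\Delta_{\hg}+\frac{n-2}{4(n-1)}R_{\hg}$, and let $\omega_n$ be the volume of the unit $n$-sphere.

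\begin{prop}\label{subsolution}
Let $p_j\in X_j$. Suppose that $d(p_j,\cdot)-b_j$ converges locally uniformly on $N$ to a function $d$ which is bounded below. Suppose also that either $b_j=0$, in which case we set $\sigma=1$, or $b_j\to\infty$, in which case we set $\sigma=0$. Then $(e^{-d}/z)^s$ extends to a positive locally Lipschitz function $\psi$ on $M$, and
\begin{equation}\label{sub}
L\psi\leq\sigma\,n(n-2)\psi^{\frac{n+2}{n-2}}
\end{equation}
in the weak sense. If $\sigma=1$, then for every $R>0$
\begin{equation}\label{vol}
\left(\frac{Y(M,\hg)}{Y(S^n)}\right)_+^{n/2}\leq\frac{2^n}{\omega_n}\int_M\psi^{\frac{2n}{n-2}}\leq\liminf_{j\to\infty}\frac{\Vol B(p_j,R)}{V(R)},
\end{equation}
where $Y(\R^n)=Y(S^n)$.
\end{prop}

\begin{proof}
We work in the coordinates \eqref{asymp}, below a small height $z_0$. If $\sigma=1$ we choose $z_0$ so that this region avoids the limit of the $p_j$.

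\emph{Step 1: derivatives of $d$.} From each point $q$ there is a geodesic along which $d$ decreases at unit rate. Since $d$ is bounded below, Lemma \ref{geodesic} shows that $z$ increases along this geodesic until it reaches $z_0$. Follow it back from that height down to $q$, so that $z(t)\leq Ce^{-t/2}$. Let $\xi$ be the covector dual to its velocity, and let $\xi'=(\xi_1,\dots,\xi_n)$. We have $z|\xi|\leq C$, so Hamilton's equations and \eqref{asymp} give
\[
|\dot\xi'|\leq C\big(z^{1/4}+z|\xi'|\big).
\]
By Gronwall's inequality $|\xi'|\leq C(z_0)$. At points where $d$ is differentiable, $\xi$ is its differential. Thus $\del_yd=O(1)$ almost everywhere, and $|\N d|=1$ then gives $D_0d=-1+O(z^2)$.

Set $\Psi=(e^{-d}/z)^s$ and $t=\log z$. We have shown that $\del_y\Psi=O(1)$ and $\Psi_t=O(z^2)$. So $\Psi$ converges locally uniformly, as $z\to0$, to a positive Lipschitz function $\psi$. It does not depend on the chart, since the ratio of the height functions of two charts tends to one.

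\emph{Step 2: the differential inequality.} The Laplacian comparison theorem passes to the limit. It gives $\Delta d\leq n\coth d$ if $\sigma=1$, and $\Delta d\leq n$ if $\sigma=0$. Hence $G=e^{-sd}=z^s\Psi$ satisfies
\[
\int\langle\N G,\N\zeta\rangle-s(n-s)G\zeta\;dv_g\leq\sigma\,n(n-2)\int\big(1+O(z^2)\big)e^{-2d}G\zeta\;dv_g
\]
for test functions $\zeta\geq0$. Take $\zeta=z^{n-s-2}\chi(y)\rho(t)$. Here $\chi\geq0$ is a fixed test function, and $\rho\geq0$ is supported in $[-2T,-T]$, with $\int\rho\,dt=1$ and $|\rho'|\leq CT^{-2}$.

The tangential $D$-derivatives of $G$ and $\zeta$ carry an extra factor of $z$. So the terms involving $e$ contribute $O(e^{-T/4})$. Apart from these, $dv_g=z^{-n}(1-\frac12z^2\tr P)\,dt\,dv_{\hg}$. Integrating by parts once in $t$ and using $n-2s=2$, the left side becomes
\[
\iint\Big(z^{-2}\Psi_t\,\chi\rho'+\big(\langle\N\Psi,\N\chi\rangle_{\hg}+s(\tr P)\Psi\chi\big)\rho\Big)\,dt\,dv_{\hg}+O(e^{-T/4}).
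\]
The first term is $O(1/T)$ by Step 1, and $s\tr P=\frac{n-2}{4(n-1)}R_{\hg}$. Letting $T\to\infty$ proves \eqref{sub}.

\emph{Step 3: volume.} Let $\sigma=1$, and let $K$ be a compact subset of the base of a chart. Over $K$ the set $\{d<R\}$ is given by $z>(1+o(1))e^{-R}\psi^{-1/s}$. As $R\to\infty$ its volume is therefore
\[
\frac{e^{nR}}n\Big(\int_K\psi^{\frac{2n}{n-2}}+o(1)\Big),\qquad\text{while}\qquad V(R)\sim\frac{\omega_ne^{nR}}{2^nn}.
\]
By Lemma \ref{overlap}(ii), the regions over disjoint compact sets are disjoint at small heights, so these volumes may be added. Compact subsets of $N$ embed almost isometrically in $X_j$, and the volume ratio in $X_j$ is nonincreasing in $R$. This gives the second inequality in \eqref{vol}.

In particular $\psi\in L^{2n/(n-2)}$. Test \eqref{sub} with $\psi$ if $M$ is closed. On $\R^n$ test it with $\chi^2\psi$, where $\chi$ cuts off on a large annulus; the term $\int\psi^2|\N\chi|^2$ tends to zero by H\"older's inequality. Normalize the Yamabe constant as the infimum of $\int fLf/\|f\|^2_{2n/(n-2)}$, so that $Y(S^n)=\frac14n(n-2)\omega_n^{2/n}$. We obtain $Y\leq n(n-2)\big(\int\psi^{2n/(n-2)}\big)^{2/n}$, which is the first inequality.
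\end{proof}

\begin{lemma}\label{flat}
Suppose $M=\R^n$. Then $(X_j,o_j)$ converges smoothly to $\HH^{n+1}$. Moreover there are half-space coordinates on $\HH^{n+1}$ in which every limit chart $F_a$ is $O(z)$-close to the identity near its center.
\end{lemma}

\begin{proof}
By \eqref{vol} and Bishop's inequality, $\Vol B(o_j,R)/V(R)\to1$ for every $R$. Einstein manifolds with this property converge smoothly to hyperbolic space \cite{And90,CC}.

Let $p\in\HH^{n+1}$ and apply Proposition \ref{subsolution} to a sequence $p_j\to p$. Equality holds throughout \eqref{vol}. So $\psi$ is an extremal of the Sobolev inequality, and $\int\psi^{2n/(n-2)}=2^{-n}\omega_n$. By the classification of extremals there are $Z(p)>0$ and $Y(p)\in\R^n$ with
\begin{equation}\label{bubble}
\lim_{z\to0}2z\cosh d\big(p,F_a(z,y)\big)=\frac{Z(p)^2+|y-Y(p)|^2}{Z(p)}.
\end{equation}
The left side is linear in $p$ in the hyperboloid model. Hence
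\[
(\alpha,b,\gamma)=\big(1/Z,\ Y/Z,\ (Z^2+|Y|^2)/Z\big)
\]
is a linear function of $p$. It satisfies $\alpha\gamma-|b|^2=1$, so it is a Lorentz isometry. Thus $(Z,Y)$ are half-space coordinates.

In these coordinates,
\[
2\cosh d(p,q)=\frac{Z(p)^2+Z(q)^2+|Y(p)-Y(q)|^2}{Z(p)Z(q)}.
\]
Since \eqref{bubble} holds for every $p$, locally uniformly in $y$, the functions $\log(Z/z)$ and $Y-y$ on the chart $F_a$ tend to zero at the base. They are harmonic. By Lemma \ref{barrier} and Schauder estimates they are $O(z^2)$, with all their $D$-derivatives.
\end{proof}

\section{Proof of Theorem \ref{collar}}

In view of \eqref{main}, it is enough to prove the following.

\begin{prop}\label{radius}
There are $\epsilon,r_0>0$, depending only on $n$, such that if $|\hg_{ij}-\delta_{ij}|\leq\epsilon$ on $\{|y|<1\}$, then there is a harmonic chart of radius $r_0$ at $0$.
\end{prop}

\begin{proof}
Suppose not, and take counterexamples $X_j$ with $\epsilon_j\to0$. Let $r_j(a)$ be the supremum of the radii of harmonic charts at $a$, so that $r_j(0)\to0$. This function is positive by section 2, and it is $1$-Lipschitz because charts can be restricted.

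Choose $a_j$ to minimize $r_j(a)/(\frac12-|a|)$ over $|a|<\frac12$. Translate and rescale so that $a_j=0$ and $r_j(0)=1$. Then $r_j\geq\frac12$ on balls exhausting $\R^n$, and $\hg_j$ converges uniformly to the Euclidean metric. We are in the situation of section \ref{limits}, with charts $F_{j,a}$ of radius $\frac13$. We will construct a harmonic chart of radius $2$ at $0$, which is a contradiction.

By Lemma \ref{flat} there are embeddings $G_j$ into $X_j$ of an exhaustion of the upper half-space such that $G_j^*g_j$ converges smoothly to the hyperbolic metric and $G_j^{-1}F_{j,a}\to F_a$. Choose a fine finite net of centers $a$ in $\{|y|\leq5\}$, with a subordinate partition of unity $\chi_a(y)$. Choose a cutoff function $\chi$ equal to one on $[0,1]$ and to zero on $[2,\infty)$. Let $z_1>0$ be small, and then let $j$ be large.

The maps $F_{j,a}$ are $O(z)$-close to one another by Lemma \ref{overlap}(i). By Lemma \ref{flat} they are $O(z)$-close to $G_j$ at heights between $z_1$ and a fixed small constant. We may therefore define $F^\sharp:B^+(0,4)\to X_j$ as the Riemannian center of mass of the $F_{j,a}$ and $G_j$, with weights $\chi_a(y)\chi(z/z_1)$ and $1-\chi(z/z_1)$. Then $F^\sharp=G_j$ where $z\geq2z_1$. At small heights $F^\sharp$ is locally of the form $F_{j,a}\circ T$, where $T$ is $O(z)$-close to the identity with constants independent of $z_1$ and $j$.

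In particular $F^\sharp$ has the correct boundary values. Where $z\leq2z_1$, estimate \eqref{main} shows that the pullback metric satisfies
\[
|u|_4\leq C(\epsilon_j+z),\qquad|\Delta\log z+n|_3+|z^{-1}\Delta y|_3\leq Cz.
\]
Where $z\geq2z_1$, these quantities tend to zero as $j\to\infty$. So the inequalities required in Lemma \ref{correct} hold.

It remains to check that $F^\sharp$ is injective. Suppose $F^\sharp(z,y)=F^\sharp(z',y')$ with $z\leq z'$. Fix a small $\theta'>0$ independent of $z_1$.

If $z'\leq\theta'$, then Lemma \ref{overlap}(ii) gives $|y-y'|\leq C\theta'$. Both points then lie in a small half-ball on which $F^\sharp=F_{j,a}\circ T$. The map $T$ is injective there, since it is $C^1$-close to the identity in the hyperbolic metric. So the points coincide.

If $z'>\theta'$, the common image lies at a bounded distance from $o_j$. It is therefore at a bounded distance from $F_{j,a}(\frac1{10},a)$, where $a$ is the center nearest to $y$. A path from $F^\sharp(z,y)$ to this point must cross the embedded chart $F_{j,a}$, so its length is at least $c\log(1/z)-C$. Hence $z\geq z_2$, where $z_2>0$ does not depend on $z_1$. Choose $2z_1<z_2$. Then both points lie where $F^\sharp=G_j$, and again they coincide.

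Lemma \ref{correct} now gives a harmonic chart of radius $2$.
\end{proof}

\section{Proofs of Theorems \ref{existence}, \ref{unique} and \ref{volume}}

Let $(M,c_0)$ be closed and connected. Choose a representative $\hg_0$ so large that each point is the center of a coordinate unit ball on which $|(\hg_0)_{ij}-\delta_{ij}|\leq\epsilon/2$. If $\dil(c,c_0)$ is small, the representative of $c$ with the volume form of $\hg_0$ satisfies the hypothesis of Proposition \ref{radius} on all these balls.

Fix $r_1\ll r_0$ and finitely many centers whose $r_1$-balls cover $M$. In a Poincar\'e-Einstein manifold with boundary component $(M,c)$, we define the \emph{collar} to be the union of the corresponding half-balls of radius $r_1$. By Lemma \ref{overlap}(i), its frontier in $X$ consists of points whose height is bounded below. So the frontier lies at a bounded distance from the base point.

\begin{proof}[Proof of Theorem \ref{volume}]
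Let $X_j$ have boundary component $(M,c_j)$, where $\dil(c_j,c_0)\to0$. Then section \ref{limits} applies.

We first show that the complement of the collar stays at a bounded distance from $o_j$. Otherwise there are points $p_j$ outside the collar with $b_j=d(p_j,o_j)\to\infty$. A geodesic from $p_j$ into the collar must cross the frontier. So a subsequence of $d(p_j,\cdot)-b_j$ converges on the limit collar to a function which is bounded below. Proposition \ref{subsolution} then gives a positive function $\psi$ with $L\psi\leq0$, which contradicts $Y(c_0)>0$. In particular $\del X_j=M$ for large $j$.

Now let $p_j\in X_j$ be arbitrary, and pass to a subsequence. If $d(p_j,o_j)$ is bounded, the volume estimate follows from \eqref{vol}. If $d(p_j,o_j)\to\infty$, then $p_j$ lies in the collar at a height tending to zero. Applying \eqref{main} on small half-balls shows that $B(p_j,R)$ converges to a hyperbolic ball. The volume ratio then tends to one, and $Y(c_0)\leq Y(S^n)$. The theorem follows by contradiction.
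\end{proof}

This proof also yields a compactness statement.

\begin{lemma}\label{compact}
Let $Y(c_0)>0$. There is $\delta>0$ with the following property. Let $X_j$ be fillings of classes $c_j$, with uniformly bounded curvature. Suppose $c_j\to c$ smoothly, where $\dil(c,c_0)<\delta$. Then a subsequence converges to a filling $(X,g)$ of $c$. More precisely, let $\hg_j\to\hg$ be the representatives, let $x$ be as in \eqref{normal}, and let $\chi$ be a cutoff function equal to one near the boundary. There are diffeomorphisms $\Theta_j:X\to X_j$, extending to the identity of $M$, such that for every $m$
\[
\Theta_j^*g_j-g-\chi x^{-2}(\hg_j-\hg)\to0\quad\text{in }x^{1/4}C^m(X,g).
\]
\end{lemma}

\begin{proof}
For small $\delta$, the proof above bounds the diameter of the complement of the collar from above and the volume of unit balls from below. So a subsequence converges smoothly on compact sets. By section \ref{limits} the limit is a filling of $c$.

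Define $\Theta_j$ by patching the maps $F_{j,a}F_a^{-1}$ with the interior convergence maps, as in the proof of Proposition \ref{radius}. By Lemma \ref{overlap}(i) and Proposition \ref{estimate}(a), the displayed tensor is bounded in $x^{1/2}C^m$. It tends to zero on compact sets, so it tends to zero in $x^{1/4}C^m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
Use stereographic coordinates. The class $c$ then has a representative on $\R^n$ which is uniformly Lipschitz and satisfies $|\hg_{ij}-\delta_{ij}|\leq\epsilon'$, where $\epsilon'=C\delta_n$.

\emph{Structure.} Let $X$ have $(S^n,c)$ as a boundary component. By Proposition \ref{radius} and scaling, there are harmonic charts at $0$ of every radius $R$. By the rescaled form of Lemma \ref{overlap}(i), they converge as $R\to\infty$. The limit is a harmonic chart $F$ defined on the whole half-space. By \eqref{main} it satisfies $|u|_m\leq C_m\epsilon'$.

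The metric $F^*g$ is therefore complete, and so $F$ is onto. Hence $X$ is diffeomorphic to $\R^{n+1}$, has one end, and has sectional curvature $-1+O(\epsilon')$.

\emph{Uniqueness.} Let $u$ and $u'$ come from two such manifolds, and put $v=u-u'$. Write $\|f\|=\sup z^{-1/2}|f|$. The function $v$ is bounded, and $\|v\|<\infty$ by Proposition \ref{estimate}(a). Subtract the equations of Lemma \ref{equations} for $u$ and $u'$. Schauder estimates give $\|D^mv\|\leq C_m\|v\|$. The differences of the nonlinear terms, including those arising from the two Laplacians, are then $O(\epsilon'\|v\|z^{1/2})$, and so are their $D$-derivatives.

Consider first \eqref{eqk}. Apply the Omori-Yau maximum principle to the components of $\pm(k-k')-C\epsilon'\|v\|z^{1/2}$. These functions are bounded above, and they can approach a positive supremum only where $z$ is bounded above and below. If $v\neq0$ and $C$ is large, their Laplacians are bounded below by a positive constant there, by Lemma \ref{barrier}. So they are nonpositive. With Schauder estimates this gives
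\[
\|D^m(k-k')\|\leq C_m\epsilon'\|v\|.
\]
Now \eqref{odep} gives $D_0\big(z^{-n}(\phi-\phi')\big)=O(\epsilon'\|v\|z^{1/2-n})$. Integrating from $z=\infty$ yields $\|\phi-\phi'\|\leq C\epsilon'\|v\|$. By \eqref{eqp} the same bound holds for $D(\phi-\phi')$. Integrating \eqref{odeb} in the same way gives $\|\beta-\beta'\|\leq C\epsilon'\|v\|$.

Thus $\|v\|\leq C\epsilon'\|v\|$, and $v=0$ if $\delta_n$ is small. The map $F'F^{-1}$ is an isometry which extends to the identity on $\R^n$, and hence on its one-point compactification $S^n$.

\emph{Existence.} Join the round metric to a nearby representative of $c$ by a segment. The set of parameters for which a filling exists contains $0$. All these fillings have curvature $-1+O(\epsilon')$, so the set is closed by Lemma \ref{compact}. By Lee's theorem \cite[Theorem A]{Lee}, every class sufficiently close in $C^{2,\alpha}$ to the conformal infinity of a nonpositively curved filling is fillable. So the set is also open.
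\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
We follow Anderson's degree argument \cite{And08}, with Lemma \ref{compact} providing properness.

We first claim that the fillings on $B^4$ of classes sufficiently close to $c_0$ in dilatation have uniformly bounded curvature. Otherwise, rescale at points of almost maximal curvature. By Theorem \ref{volume}, a limit is a complete nonflat Ricci-flat four-manifold with Euclidean volume growth. Such a manifold is ALE \cite{BKN,CN}, and its compact subsets embed in $B^4$. No such ALE space exists \cite{And08,CGQ}, which proves the claim.

Each positive class on $S^3$ thus has an open dilatation ball on which Lemma \ref{compact} applies to all fillings on $B^4$. Let $\mathcal U$ be the union of these balls, and let $c$ lie in the ball about $c_0$. The space of metrics of positive scalar curvature on $S^3$ is path connected \cite{Mar}. So there is a smooth path of metrics $\hg_t$, $0\leq t\leq1$, from the round metric to a representative of $c$, with all its classes in $\mathcal U$.

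We use the following facts from the local deformation theory \cite{And10,Biq,GL,Lee}. Let $g$ be a filling of $\hg$ on $B^4$.
\begin{itemize}
\item A neighborhood of $g$ in the moduli space of fillings is parametrized by the metrics $g+\chi x^{-2}(\hat h-\hg)+h$ for which $\mathcal Q(\hat h,h)=0$. Here $\hat h$ is near $\hg$, $h$ is small in $x^{1/4}C^{2,\alpha}$, and $\mathcal Q$ is the Einstein operator in Bianchi gauge. Every nearby Einstein metric of this form can be put in this gauge.
\item The map $\mathcal Q$ is smooth, and it is Fredholm of index zero in $h$.
\item The full differential of $\mathcal Q$ is onto, since $\pi_1(B^4,S^3)=0$. At the hyperbolic metric the differential in $h$ is invertible.
\end{itemize}

By Lemma \ref{compact}, the space of fillings on $B^4$ over the path $\hg_t$ is compact. Over $t=0$ it consists of the hyperbolic metric alone, by Theorem \ref{unique}. Compactness lets us choose a finite dimensional space $W$ of smooth symmetric tensors on $S^3$ such that the family $\hg_t+tw$ is transverse to the boundary map for small $w\in W$. By Sard's theorem and Lemma \ref{compact}, for almost every small $w$ the fillings over the path $t\mapsto\hg_t+tw$ form a compact one-manifold with boundary over $t=0$ and $t=1$.

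Suppose $c$ has no filling on $B^4$. By Lemma \ref{compact}, the same is true of $[\hg_1+w]$ for small $w$. The one-manifold then has exactly one boundary point, which is impossible.
\end{proof}

\section{Remarks on large dilatation}

\begin{rmk}
Some restriction on the dilatation is needed in Theorem \ref{unique}. Sufficiently squashed Berger metrics on $S^3$ have positive scalar curvature, so they bound fillings on the ball. They also bound AdS-Taub-Bolt metrics, which have $b_2=1$; see \cite{Li}. It would be interesting to know the optimal value of $\delta_n$.
\end{rmk}

\begin{rmk}
Positivity of $c_0$ plays no role in Theorem \ref{collar}. It is used only to bound the diameter of the complement of the collar, and hence the volume of unit balls. For a general class on $S^3$, our argument leaves open the possibility that the fillings degenerate far from the boundary.
\end{rmk}

This is what stands between Theorem \ref{existence} and an answer to the following question.

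\begin{ques}
Does every conformal class on $S^3$ have a filling on $B^4$? If not, is every class the conformal infinity of a complete Einstein four-manifold whose other ends have finite volume?
\end{ques}

\begin{thebibliography}{99}

\bibitem{And90} M. T. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. \textbf{102} (1990).

\bibitem{And08} M. T. Anderson, \emph{Einstein metrics with prescribed conformal infinity on 4-manifolds}, Geom. Funct. Anal. \textbf{18} (2008).

\bibitem{And10} M. T. Anderson, \emph{On the structure of conformally compact Einstein metrics}, Calc. Var. Partial Differential Equations \textbf{39} (2010).

\bibitem{BL} E. Bahuaud and J. M. Lee, \emph{Low regularity Poincar\'e-Einstein metrics}, Proc. Amer. Math. Soc. \textbf{146} (2018).

\bibitem{BKN} S. Bando, A. Kasue and H. Nakajima, \emph{On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. \textbf{97} (1989).

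\bibitem{Biq} O. Biquard, \emph{M\'etriques d'Einstein asymptotiquement sym\'etriques}, Ast\'erisque \textbf{265} (2000).

\bibitem{BH} O. Biquard and M. Herzlich, \emph{Analyse sur un demi-espace hyperbolique et poly-homog\'en\'eit\'e locale}, Calc. Var. Partial Differential Equations \textbf{51} (2014).

\bibitem{CG} S.-Y. A. Chang and Y. Ge, \emph{On the problem of filling by a Poincar\'e-Einstein metric in dimension 4}, preprint (2025).

\bibitem{CGJQ} S.-Y. A. Chang, Y. Ge, X. Jin and J. Qing, \emph{Perturbation compactness and uniqueness for a class of conformally compact Einstein manifolds}, Adv. Nonlinear Stud. \textbf{24} (2024).

\bibitem{CGQ} S.-Y. A. Chang, Y. Ge and J. Qing, \emph{Compactness of conformally compact Einstein 4-manifolds II}, Adv. Math. \textbf{373} (2020).

\bibitem{CC} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. \textbf{46} (1997).

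\bibitem{CN} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. \textbf{182} (2015).

\bibitem{CDLS} P. T. Chru\'sciel, E. Delay, J. M. Lee and D. N. Skinner, \emph{Boundary regularity of conformally compact Einstein metrics}, J. Differential Geom. \textbf{69} (2005).

\bibitem{DJ} S. Dutta and M. Javaheri, \emph{Rigidity of conformally compact manifolds with the round sphere as the conformal infinity}, Adv. Math. \textbf{224} (2010).

\bibitem{FG} C. Fefferman and C. R. Graham, \emph{$Q$-curvature and Poincar\'e metrics}, Math. Res. Lett. \textbf{9} (2002).

\bibitem{GL} C. R. Graham and J. M. Lee, \emph{Einstein metrics with prescribed conformal infinity on the ball}, Adv. Math. \textbf{87} (1991).

\bibitem{GH} M. J. Gursky and Q. Han, \emph{Non-existence of Poincar\'e-Einstein manifolds with prescribed conformal infinity}, Geom. Funct. Anal. \textbf{27} (2017).

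\bibitem{GSW} M. Gursky, J. Streets and M. Warren, \emph{Existence of complete conformal metrics of negative Ricci curvature on manifolds with boundary}, Calc. Var. Partial Differential Equations \textbf{41} (2011).

\bibitem{Lee} J. M. Lee, \emph{Fredholm operators and Einstein metrics on conformally compact manifolds}, Mem. Amer. Math. Soc. \textbf{183} (2006).

\bibitem{Li} G. Li, \emph{Unbounded second Betti numbers of conformally compact Einstein manifolds with uniformly positive Yamabe constants at conformal infinity}, arXiv:2612.24855.

\bibitem{LQS} G. Li, J. Qing and Y. Shi, \emph{Gap phenomena and curvature estimates for conformally compact Einstein manifolds}, Trans. Amer. Math. Soc. \textbf{369} (2017).

\bibitem{Loh} J. Lohkamp, \emph{Curvature $h$-principles}, Ann. of Math. \textbf{142} (1995).

\bibitem{Lor} J. Loren, \emph{Sharp Yamabe bounds for spherical three-space forms via four-dimensional Poincar\'e-Einstein compactness}, arXiv:2610.18793.

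\bibitem{Mar} F. C. Marques, \emph{Deforming three-manifolds with positive scalar curvature}, Ann. of Math. \textbf{176} (2012).

\bibitem{MWYZ} L. Mazurowski, T. Wang, X. Yao and X. Zhou, \emph{A Poincar\'e-Einstein Liouville theorem and the Yamabe invariant of lens spaces}, arXiv:2611.08957.

\bibitem{Sim} M. Simon, \emph{Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature}, Comm. Anal. Geom. \textbf{10} (2002).

\bibitem{WY} E. Witten and S.-T. Yau, \emph{Connectedness of the boundary in the AdS/CFT correspondence}, Adv. Theor. Math. Phys. \textbf{3} (1999).

\end{thebibliography}

\end{document}
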